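\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{thm}{section}
\numberwithin{equation}{section}

\newcommand{\sB}{{\mathcal B}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sH}{{\mathcal H}}
\newcommand{\sI}{{\mathcal I}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sQ}{{\mathcal Q}}
\newcommand{\sX}{{\mathcal X}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Fr}{{\rm Fr}}
\newcommand{\gr}{{\rm gr}}
\newcommand{\ch}{{\rm ch}}
\newcommand{\pr}{{\rm pr}}
\newcommand{\Fil}{{\rm Fil}}
\newcommand{\Ca}{{\mathbf C}^{-1}}

\begin{document}

\title[Chern classes of flat bundles]{Bloch's conjecture on flat bundles in positive characteristic}
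\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $X$ be a smooth projective variety over an algebraically closed field of characteristic $p>0$, and let $E$ be a stratified or a numerically flat bundle on $X$. We prove that $c_n(E)$ lies in the $n$-th step of S.~Saito's filtration on $CH^n(X)_\Q$, hence in the last step of any Bloch-Beilinson filtration. This is the characteristic $p$ form of a conjecture of Bloch. If $X$ and a normal crossings divisor on it lift modulo $p^2$, the same holds for semistable logarithmic connections and Higgs bundles of rank at most $p$ with trivial $\ell$-adic Chern classes. For a family of varieties, the theorem yields an $\ell$-adic counterpart of the partial vanishing studied in \cite{BE}, and an analogue of Reznikov's theorem.
\end{abstract}
\maketitle

\section{Introduction}

Let $f:\sX\to S$ be a smooth projective morphism of smooth varieties in characteristic zero, and let $E$ be a bundle on $\sX$ with a connection along the fibers. The Atiyah class of $E$ then involves only differentials from the base, so the class of $c_n(E)$ in $H^n(\sX,\Omega^n_\sX)$ comes from $H^n(\sX,f^*\Omega^n_S)$. This is the starting point of the theory of relative differential characters of Bloch and Esnault \cite{BE}. The corresponding statement for cycles is a conjecture of Bloch (\cite{Bl}, see \cite[Conjecture 1.1]{La6}). It predicts that a flat bundle $E$ on a smooth projective complex variety $X$ satisfies
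\begin{equation}\label{bloch}
c_n(E)\in F^nCH^n(X)_\Q\qquad (n\ge 1),
\end{equation}
where $F$ is the Bloch-Beilinson filtration. That filtration is itself conjectural \cite{Ja2}. We read \eqref{bloch} with the filtration of S.~Saito \cite{Sa}, which is defined unconditionally and is contained in any Bloch-Beilinson filtration.

Over the complex numbers, Reznikov \cite{Re} showed that $c_n(E)$ is torsion in Deligne cohomology for $n\ge2$, which is the Hodge theoretic form of $c_n(E)\in F^2$. In characteristic $p$, Langer \cite[Theorem 0.3]{La6} proved the weak form of the conjecture for semistable connections of small rank on varieties which lift modulo $p^2$. Namely, Chern classes which vanish numerically are torsion modulo algebraic equivalence, and are torsion in the Chow group if the ground field is $\bar\F_p$. Over a larger field they need not be torsion, and the question is how deep in the filtration they lie.

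The purpose of this note is to prove \eqref{bloch} over every algebraically closed field of characteristic $p$, for all $X$ and all $n$. The word ``flat'' needs some care there, since the Frobenius pullback of any bundle has an integrable connection. We treat stratified bundles, that is $\sO$-coherent $\mathcal D$-modules, and numerically flat bundles, with no further hypothesis. We also treat semistable logarithmic connections and Higgs bundles with trivial $\ell$-adic Chern classes, under Langer's hypotheses on rank and lifting. The precise statement is theorem \ref{main}. No conjecture on algebraic cycles is assumed. The method depends on Frobenius, and Bloch's conjecture in characteristic zero remains open. For a flat bundle in characteristic zero we obtain \eqref{bloch} only after reduction modulo $p$ (corollary \ref{red}).

The proof compares two rates of growth. Frobenius pullback multiplies $c_n$ by $p^n$. On the other hand, the height of a family of bundles is a second Chern number, so it is multiplied by at most $p^2$. We thus obtain correspondences on a parameter variety whose $m$-th iterates act on homology of degree $j$ with size about $p^{jm}$ at most. For $j<n$ this is too small to account for the factor $p^{nm}$. It follows that some correspondence kills the homology of degree $j$ and leaves $c_n$ unchanged, and this is what Saito's filtration asks for.

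Several ingredients are borrowed. The estimate for traces in section 2 follows J.~Xie \cite{Xi}, who composes a correspondence with powers of Frobenius and applies the Weil conjectures; see also Truong \cite{Tr}. The use of the trace form there is modeled on Jannsen \cite{Ja1}. Passing to the Zariski closure of a Frobenius orbit, in section 3, is an idea of Esnault and Mehta \cite{EM}. For connections, Frobenius pullback is replaced by the Higgs-de Rham flow of Lan, Sheng and Zuo \cite{LSZ2} and Langer \cite{La4}, \cite{La5}.

Heights are discussed in section 4, and the theorem is proved in section 5. In the last section we return to families.

\section{Correspondences}

Throughout, $k$ is an algebraically closed field of characteristic $p>0$, and varieties are irreducible. Chow groups and correspondences have rational coefficients. We write $H^*$ for cohomology with coefficients in $\Q_\ell$, $\ell\ne p$, and omit Tate twists until section 6.

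\begin{defn}\label{fil}
A system of decreasing filtrations $G^j$ on the Chow groups of all smooth projective $k$-varieties, with $G^0=CH$, is {\it admissible} if for every correspondence $\gamma_*:CH^s(Y)\to CH^r(X)$
\begin{itemize}
\item[a)] $\gamma_*G^j\subset G^j$;
\item[b)] $\gamma_*G^j\subset G^{j+1}$ whenever $\gamma_*:H^{2s-j}(Y)\to H^{2r-j}(X)$ is zero.
\end{itemize}
{\it Saito's filtration} $F$ is the smallest admissible system. Thus $F^0=CH$ and
$$F^{j+1}CH^r(X)=\sum_{Y,\gamma}\gamma_*F^jCH^s(Y),$$
the sum being over all $Y$ and all $\gamma$ which vanish on $H^{2s-j}(Y)$.
\end{defn}

A Bloch-Beilinson filtration is admissible by its axioms, so it contains $F$. So does the variant in \cite{Sa} in which $\gamma$ is only required to vanish modulo coniveau.

Let $Y$ be a smooth projective variety of dimension $e\ge1$, with a very ample divisor $A$. The algebra $CH^e(Y\times Y)$ acts, from the first factor to the second, on $CH_0(Y)=CH^e(Y)$ and on $H_j(Y):=H^{2e-j}(Y)$. Let $\tau_j$ be the trace on $H_j(Y)$. For a cycle $W$ of dimension $e$ on $Y\times Y$ put
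$$d_i(W)=\deg(W\cdot A_1^{e-i}\cdot A_2^i),\qquad A_1=\pr_1^*A,\quad A_2=\pr_2^*A .$$

\begin{prop}\label{trace}
Let $c\in CH^e(Y\times Y)$ and $j\ge0$.
\begin{itemize}
\item[a)] The number $\tau_j(c)$ is rational.
\item[b)] There are constants $\kappa$ and $b$ with the following property. Let $W\subset Y\times Y$ be a subvariety of dimension $e$ dominating the first factor, and let $\lambda\ge2$ be a real number with $d_1(W)\le\lambda\, d_0(W)$. Then
$$|\tau_j(c\circ W)|\le\kappa\, d_0(W)\,(\log\lambda)^b\,\lambda^{j/2}.$$
\end{itemize}
\end{prop}
\begin{proof}
We may assume $j\le2e$. The Khovanskii-Teissier inequalities \cite[1.6]{Lz} for the nef classes $A_1,A_2$ on $W$ give
\begin{equation}\label{kt}
d_i(W)\le\lambda^i\,d_0(W)\qquad(0\le i\le e).
\end{equation}
From now on we use only that $W$ is an effective cycle satisfying \eqref{kt}.

The variety $Y$, embedded by $A$, has a smooth model over a finitely generated $\bar\F_p$-subalgebra of $k$. A homomorphism from this algebra to $\bar\F_p$ extends to a place of $k$. Specialization at this place identifies the cohomology rings, and takes the class of a subvariety of $Y\times Y$ to the class of its flat limit, which is effective. So we may assume that $k=\bar\F_p$ and that $(Y,A)$ is defined over a field $\F_q$, which does not depend on $W$.

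Let $\Phi$ be the $q$-th power endomorphism of $Y$. Its characteristic polynomial on $H_j(Y)$ has rational coefficients and roots of absolute value $q^{j/2}$ \cite{De}. The projector $\pi_j$ onto $H_j(Y)$ is a polynomial in $\Phi$ with rational coefficients \cite{KM}. By the Lefschetz formula, $\tau_j(c)$ is up to sign the intersection number of $c\circ\pi_j$ with the diagonal. This proves a). It also shows that $\tau_j$ defines a linear form on the finite dimensional real algebra $\sN$ of correspondences modulo numerical equivalence. Fix a norm on $\sN$.

The sequence $\pi_j\Phi^t$ in $\sN$ satisfies the linear recurrence given by the characteristic polynomial above. Hence, for some $\kappa_1$ and $b$,
\begin{equation}\label{rec}
\|\pi_j\Phi^t\|\le\kappa_1\,t^b\,q^{jt/2}\qquad(t\ge1).
\end{equation}
Next, there is $\kappa_2$ such that every effective $\Gamma$ satisfies
\begin{equation}\label{norm}
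\|\Gamma\|\le\kappa_2\sum_id_i(\Gamma).
\end{equation}
Indeed, $CH^e(Y\times Y)$ is spanned by products $\prod c_{i_\nu}(G_\nu)$ with $G_\nu$ globally generated. By positivity of Schur polynomials \cite[Example 12.1.7]{Fu}, the degree of such a product on $\Gamma$ lies between $0$ and the degree of $\prod c_1(G_\nu)^{i_\nu}$. The latter is at most a fixed multiple of $\Gamma\cdot(A_1+A_2)^e$.

In $\sN$ one has $\Phi^{-1}=q^{-e}\cdot{}^t\Phi$. So $\Phi^{-t}\circ W=q^{-et}(1\times\Phi^t)^*W$ is effective, because $\Phi$ is flat. Since $\Phi^*A=qA$, its degrees are
$$d_i(\Phi^{-t}\circ W)=q^{-it}d_i(W).$$
Let $t$ be the least integer with $q^t\ge\lambda$. By \eqref{kt} and \eqref{norm},
$$\|\Phi^{-t}\circ W\|\le(e+1)\,\kappa_2\,d_0(W).$$
Now b) follows from \eqref{rec} and the identity
$$\tau_j(c\circ W)=\tau_j\big(c\circ(\pi_j\Phi^t)\circ(\Phi^{-t}\circ W)\big).$$
\end{proof}

\begin{prop}\label{key}
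Let $\psi$ be a linear map from $CH_0(Y)$ to a $\Q$-vector space, and let $n\ge1$, $\rho\ge2$ be integers. Suppose that for every $m\ge1$ there is a subvariety $W_m\subset Y\times Y$, generically finite of degree $\delta_m\ge1$ over the first factor, such that
$$\psi\circ W_{m*}=\delta_m\,\rho^{nm}\,\psi,\qquad d_1(W_m)=O(\delta_m\,\rho^{2m}).$$
Then $\psi(CH_0(Y))=\psi(F^nCH_0(Y))$.
\end{prop}
\begin{proof}
We may assume $\psi\ne0$. The elements $a\in CH^e(Y\times Y)$ with $\psi\circ a_*\in\Q\psi$ form a subalgebra $\sB$, and the rule $\psi\circ a_*=\chi(a)\psi$ defines an algebra homomorphism $\chi:\sB\to\Q$.

Fix $j<n$. Choose $c_1,\ldots,c_u\in\sB$ whose images in ${\rm End}\,H_j(Y)$ have the same $\Q_\ell$-span as the image of $\sB$. By proposition \ref{trace} a), the linear forms $a\mapsto\tau_j(c_i\circ a)$ on $\sB$ have values in $\Q$. Their common kernel is
$$\sI=\{a\in\sB\ |\ \tau_j(c\circ a)=0\text{ for all }c\in\sB\}.$$

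Suppose that $\chi$ vanishes on $\sI$. Then $\chi$ is a rational linear combination of these forms, so there is $c\in\sB$ with $\chi(a)=\tau_j(c\circ a)$ for all $a\in\sB$. Take $a=W_m$. As $d_0(W_m)=\delta_mA^e$, proposition \ref{trace} b) applies with $\lambda$ a fixed multiple of $\rho^{2m}$, and gives
$$\rho^{nm}=O(m^b\rho^{jm}).$$
This is impossible for $j<n$.

Hence there is $a\in\sI$ with $\chi(a)=1$. All positive powers of $a$ have trace zero on $H_j(Y)$, so some power $\Pi_j$ of $a$ acts on $H_j(Y)$ as zero. By definition \ref{fil}, $\Pi_j$ maps $F^jCH_0(Y)$ to $F^{j+1}CH_0(Y)$. Thus $\Pi=\Pi_{n-1}\circ\cdots\circ\Pi_0$ maps $CH_0(Y)$ to $F^nCH_0(Y)$. Since $\chi(\Pi)=1$, we have $\psi=\psi\circ\Pi_*$.
\end{proof}

\section{Infinite orbits}

Let $P$ be a projective $k$-scheme with an ample line bundle $\Theta$. For a morphism $x:T\to P$ from a smooth curve, not necessarily complete, the {\it height} $h(x)$ is the degree of the pullback of $\Theta$ to the smooth completion of $T$.

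Let $X$ be a smooth projective variety and $n\ge1$. Suppose given a smooth $k$-scheme $B$ of finite type, two morphisms $s,t:B\to P$, and a class $Z\in CH^n(B\times X)$. We make two assumptions.
\begin{itemize}
\item[i)] There is a function $\phi:P(k)\to CH^n(X)$ such that
$$\phi(s(b))=Z_b,\qquad\phi(t(b))=p^nZ_b\qquad\text{for all }b\in B(k).$$
\item[ii)] For every morphism $\beta:T\to B$ from a smooth curve,
$$h(t\circ\beta)\le p^2\,h(s\circ\beta).$$
\end{itemize}
Let $R\subset P\times P$ be the image of $(s,t)$. It is a constructible set.

\begin{thm}\label{orbit}
Let $x_0,x_1,\ldots$ be points of $P(k)$ such that either $(x_m,x_{m+1})\in R$ for all $m$, or $(x_{m+1},x_m)\in R$ for all $m$. Then $\phi(x_0)$ is the image under a correspondence of an element of $F^nCH_0(Y)$, for some smooth projective variety $Y$. In particular $\phi(x_0)\in F^nCH^n(X)$.
\end{thm}
\begin{proof}
By i),
\begin{equation}\label{eig}
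\phi(x')=p^n\phi(x)\qquad\text{for every closed point }(x,x')\in R.
\end{equation}
So all $\phi(x_m)$ are nonzero multiples of each other, and it suffices to prove the assertion for one of them.

Suppose that $(x,x'):T\to P\times P$ maps the generic point of a curve $T$ into $R$. It lifts to $B$ after a finite covering and shrinking of $T$. A covering multiplies both heights by its degree, so ii) gives
\begin{equation}\label{ht}
h(x')\le p^2h(x).
\end{equation}
In particular $x'$ is constant if $x$ is. Therefore
\begin{equation}\label{dim}
\dim\pr_1(R')=\dim R'
\end{equation}
for every subvariety $R'\subset P\times P$ whose generic point lies in $R$.

\begin{lem}
There are an integer $f\ge1$ and closed subvarieties
$$N_0,N_1,\ldots,N_f=N_0\subset P,\qquad R_i\subset N_{i-1}\times N_i\quad(1\le i\le f),$$
all of the same dimension $e$, with the following properties. Each $R_i$ dominates both factors and has its generic point in $R$, and the $x_m$ lying in $N_0$ are dense in $N_0$.
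\end{lem}
\begin{proof}[proof of lemma]
After dropping finitely many terms of the sequence, the closure $M$ of $\{x_m\ |\ m\ge m_0\}$ does not depend on $m_0$. Put $e=\dim M$. Let $M'\subset P\times P$ be the closure of the given sequence of pairs. Both projections map $M'$ onto $M$. The generic points of $M'$ lie in $R$, since $R$ is constructible.

Let $N$ be a component of $M$ of dimension $e$, and choose a component $R'$ of $M'$ with $\pr_2(R')=N$. By \eqref{dim},
$$e\ge\dim\pr_1(R')=\dim R'\ge e.$$
So $R'$ has dimension $e$, and $\pr_1(R')$ is again a component of $M$ of dimension $e$. There are finitely many components, so repeating this construction leads to a cycle.
\end{proof}

If $e=0$, then $N_0$ is a point $x_m$, and \eqref{eig} gives $\phi(x_m)=p^{nf}\phi(x_m)$. So $\phi(x_m)=0$. Assume now $e\ge1$.

The generic point of $N_0$ lies in $s(B)$, so some subvariety of $B$ is dominant and generically finite over $N_0$. By \cite{dJ} there is a smooth projective variety $Y$ with a generically finite surjection $\pi:Y\to N_0$ which, on a dense open subset $Y^\circ$, factors through $s$. Extend the pullback of $Z$ from $Y^\circ\times X$ to a class $\gamma\in CH^n(Y\times X)$, and put $\psi=\gamma_*:CH_0(Y)\to CH^n(X)$. Then
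\begin{equation}\label{psi}
\psi(y)=\phi(\pi(y))\qquad\text{for }y\in Y^\circ(k).
\end{equation}
Some $x_m$ lies in $\pi(Y^\circ)$. It therefore suffices to check the hypotheses of proposition \ref{key} with $\rho=p^f$.

Fix $m\ge1$, and extend the indices of $N_i$ and $R_i$ periodically. Let $\mathbf K$ be an algebraic closure of $k(Y)$, let $y\in Y(\mathbf K)$ be the generic point, and put $\eta_0=\pi(y)$. Choose successively $\eta_i\in N_i(\mathbf K)$ such that $(\eta_{i-1},\eta_i)$ lies over the generic point of $R_i$. Finally choose $y'\in Y(\mathbf K)$ with $\pi(y')=\eta_{fm}$. It lies over the generic point of $Y$. Let
$$W'\subset Y\times P^{fm+1}\times Y$$
be the closure of $(y,\eta_0,\ldots,\eta_{fm},y')$, and let $W_m$ be its image in $Y\times Y$. Both are dominant and generically finite over the first factor. Let $\delta_m$ be the degree of $W_m$ over that factor.

On a dense open subset $W^\circ\subset W'$, the two outer coordinates lie in $Y^\circ$, and all consecutive pairs of inner coordinates lie in $R$. For a general point $v\in Y(k)$, the cycle $W_{m*}(v)$ is then a sum of $\delta_m$ points $v'$, counted with multiplicity, and $\psi(v')=p^{nfm}\psi(v)$ for each of them by \eqref{eig} and \eqref{psi}. The points of any dense open subset generate $CH_0(Y)$. Hence
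$$\psi\circ W_{m*}=\delta_m\,p^{nfm}\,\psi .$$

It remains to bound $d_1(W_m)$. As $\pi^*\Theta$ is big, we can write $a\pi^*\Theta\sim A+A'$ with $a\ge1$ and $A'$ effective, independently of $m$. Shrink $W^\circ$ so that its last coordinate avoids $A'$. Intersect $W'$ with $e-1$ general members of $|A|$, pulled back from the first factor. This gives an effective $1$-cycle $\zeta$, and all its components meet $W^\circ$, because $W'-W^\circ$ has dimension less than $e$. Write $\Theta_i$ for the pullback of $\Theta$ by the $i$-th inner coordinate. Applying \eqref{ht} to the normalizations of the components of $\zeta$, we get
$$\zeta\cdot A_2\le a\,\zeta\cdot\Theta_{fm}\le a\,p^{2fm}\,\zeta\cdot\Theta_0 .$$
After division by the degree of $W'$ over $W_m$, this reads
$$d_1(W_m)\le a\,(\pi^*\Theta\cdot A^{e-1})\,\delta_m\,p^{2fm}.$$
\end{proof}

\section{Frobenius and heights}

Let $X$ be a smooth projective variety, let $D$ be a simple normal crossings divisor, possibly empty, and put $\Omega=\Omega^1_X(\log D)$. Let $B$ be a smooth $k$-scheme, and write $\Fr$ for the absolute Frobenius. Connections on $X\times B$ are integrable, relative to $B$, and have values in $\Omega$. A Higgs sheaf on $X\times B$ is a coherent sheaf $\sE$ with a linear map $\theta:\sE\to\sE\otimes\Omega$ such that $\theta\wedge\theta=0$. We call it {\it nilpotent} if the iterate $\sE\to\sE\otimes\Omega^{\otimes p}$ is zero.

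Suppose given a lifting $(\tilde X,\tilde D)$ to $W_2(k)$. We recall the inverse Cartier transform of Ogus and Vologodsky \cite{OV}, in the form given in \cite{LSZ1} and \cite[Appendix]{LSYZ}. Choose local liftings $\Fr_\alpha$ of Frobenius to $(\tilde X,\tilde D)$. They define linear maps
$$\xi_\alpha=\tfrac1p\,d\Fr_\alpha:\Fr^*\Omega\to\Omega,\qquad h_{\alpha\beta}=\tfrac1p(\Fr_\alpha^*-\Fr_\beta^*):\Fr^*\Omega\to\sO,$$
which we pull back to $X\times B$. For $\sE$ nilpotent, $\Ca\sE$ is obtained by gluing the local connections
$$\big(\Fr^*\sE,\ \nabla_{\rm can}+\xi_\alpha(\Fr^*\theta)\big)\qquad\text{by means of}\qquad\exp\big(h_{\alpha\beta}(\Fr^*\theta)\big).$$
Here $\Fr$ is the absolute Frobenius of $X\times B$, and no lifting of $B$ is needed. The same gluing maps show that the result does not depend on the choice of the $\Fr_\alpha$.

\begin{defn}
A {\it step} on $X\times B$ is a pair $(\sE,\sE')$ of Higgs bundles of one of the following two kinds.
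\begin{itemize}
\item[(F)] Both Higgs fields are zero, and $\sE'\cong\Fr^*\sE$.
\item[(C)] A lifting $(\tilde X,\tilde D)$ is fixed, $\sE$ is nilpotent, and $\sE'\cong\gr_{\Fil}\Ca\sE$, with Higgs field $\gr\,\nabla$. Here $\Fil$ is a finite filtration by subbundles such that $\nabla\Fil^i\subset\Fil^{i-1}\otimes\Omega$.
\end{itemize}
\end{defn}

Absolute Frobenius commutes with all morphisms, so steps are preserved by base change in $B$. They are also preserved by restriction to a smooth subvariety of $X$ transversal to the strata of $D$, provided in case (C) that it lifts to a smooth subscheme of $\tilde X$. To see this, take local coordinates adapted to $\tilde D$ and to this subscheme, and let $\Fr_\alpha$ raise them to the $p$-th power.

Filtering $\sE$ by the kernels of the iterates of $\theta$, one sees that
\begin{equation}\label{kclass}
[\Ca\sE]=\Fr^*[\sE]\quad\text{in }K_0(X\times B).
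\end{equation}
By the splitting principle, $\Fr^*$ multiplies $c_i$ by $p^i$. So every step satisfies
\begin{equation}\label{chern}
c_i(\sE')=p^i\,c_i(\sE).
\end{equation}

For the rest of this section let $X=C$ be a curve, with an ample line bundle $\sO_C(1)$, and put $\chi(m)=\chi(\sO_C(m))$. Semistable Higgs bundles of rank $r$ and degree $0$ on $C$ are the same as semistable sheaves of dimension one, with Hilbert polynomial $r\chi$, on the projective completion of the total space of $\Omega$, whose support avoids infinity \cite[II, Lemma 6.8]{Si}. Here the polarization agrees with $\sO_C(1)$ on the total space. Let $P_r$ be the projective moduli scheme of all semistable sheaves with this Hilbert polynomial on the completion (\cite[I, Theorem 1.21]{Si}, \cite[Theorem 4.1]{La2}). A stable Higgs bundle is determined up to isomorphism by its point in $P_r$.

By its construction as a quotient of a Quot scheme, $P_r$ carries an ample line bundle $\Theta$ whose pullback to the base of a family $\sG$ is a fixed positive power of
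$$\det R\Gamma(C,\sG(l))^{\otimes\chi(m)}\otimes\det R\Gamma(C,\sG(m))^{\otimes-\chi(l)},$$
for fixed integers $l\gg m\gg0$. Let the base be a smooth projective curve $T$, and put
$$\nu(\sG)=-\deg\ch_2(\sG).$$
By Riemann-Roch, $\det R\Gamma(C,\sG(m))$ has degree $-\nu(\sG)+\chi(m)\deg(\sG|_{{\rm pt}\times T})$. So there is a constant $\kappa>0$ such that
\begin{equation}\label{hnu}
h(x)=\kappa\,\nu(\sG)
\end{equation}
whenever $x:T\to P_r$ is defined by a family $\sG$ all of whose fibers are semistable.

\begin{lem}\label{model}
Let $G$ be a nilpotent semistable Higgs bundle of rank $r$ and degree $0$ on $C_{k(T)}$, and let $x:T\to P_r$ be the morphism it defines. Then $h(x)\le\kappa\,\nu(\sG)$ for every torsion free Higgs sheaf $\sG$ on $C\times T$ extending $G$, with equality for some locally free $\sG$. The inequality holds without the nilpotence assumption as well.
\end{lem}
\begin{proof}
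If $G$ is nilpotent, it has a torsion free Higgs extension: take any torsion free extension of the sheaf $G$, and add to it its images under the finitely many nonzero iterates of $\theta$. Once a torsion free Higgs extension exists, Langton's theorem for Higgs sheaves \cite[Theorem 5.1]{La4} provides an extension $\sG_0$ all of whose fibers are semistable. It is locally free, and $h(x)=\kappa\,\nu(\sG_0)$ by \eqref{hnu}.

Let $\sG$ be any torsion free Higgs extension. Since $\deg G=0$, twisting by a line bundle from $T$ does not change $\nu(\sG)$. So we may assume $\sG\subset\sG_0$, with quotient $\sQ$ supported on finitely many fibers. Filter $\sQ$ by the powers of the ideals of these fibers. Each graded piece is a Higgs quotient of a fiber of $\sG_0$, hence has degree $\ge0$. The fibers have trivial normal bundle, so $\deg\ch_2(\sQ)$ is the sum of these degrees. Thus
$$\nu(\sG)=\nu(\sG_0)+\deg\ch_2(\sQ)\ge\nu(\sG_0).$$
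\end{proof}

\begin{prop}\label{height}
Let $T^\circ$ be a smooth curve, and let $(\sE,\sE')$ be a step on $C\times T^\circ$. Assume that the fibers of $\sE$ and $\sE'$ are semistable of rank $r$ and degree $0$, and let $x,x':T^\circ\to P_r$ be the corresponding morphisms. Then
$$h(x')\le p^2\,h(x).$$
\end{prop}
\begin{proof}
Let $T$ be the smooth completion of $T^\circ$. By lemma \ref{model}, the generic fiber of $\sE$ extends to a Higgs bundle $\sG$ on $C\times T$ with $h(x)=\kappa\,\nu(\sG)$.

In case (F) put $\sG'=\Fr^*\sG$. In case (C), $\sG$ is nilpotent, and we put $\sH=\Ca\sG$. Extend $\Fil$ from the generic fiber to a filtration of $\sH$ by saturated subsheaves. The linear maps $\Fil^i\to(\sH/\Fil^{i-1})\otimes\Omega$ induced by $\nabla$ vanish generically, hence everywhere. So $\sG'=\gr_{\Fil}\sH$ is a Higgs sheaf.

In both cases $\sG'$ is a torsion free extension of the generic fiber of $\sE'$, and $[\sG']=\Fr^*[\sG]$ by \eqref{kclass}. Lemma \ref{model} gives
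$$h(x')\le\kappa\,\nu(\sG')=p^2\kappa\,\nu(\sG)=p^2h(x).$$
\end{proof}

\section{Chern classes}

Let $X$ be a smooth projective variety over $k$. Stability always means slope stability with respect to a fixed ample divisor $H$.

\begin{defn}\label{flat}
A vector bundle $E$ on $X$ is {\it of flat type} if one of the following holds.
\begin{itemize}
\item[a)] $E$ is stratified: there are bundles $E_m$ with $E_0=E$ and $\Fr^*E_{m+1}\cong E_m$.
\item[b)] $E$ is numerically flat: both $E$ and its dual are nef.
\item[c)] There is a simple normal crossings divisor $D$, possibly empty, such that $(X,D)$ lifts to $W_2(k)$, and $E$ underlies a semistable integrable connection or a semistable Higgs bundle with logarithmic poles along $D$. Moreover $E$ has rank at most $p$, and $c_i(E)=0$ in $H^{2i}(X)$ for all $i>0$.
\end{itemize}
\end{defn}

\begin{thm}\label{main}
Let $E$ be of flat type. Then
$$c_n(E)\in F^nCH^n(X)\qquad\text{for all }n\ge1 .$$
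More precisely, let $Q(E)$ be any polynomial in the Chern classes of $E$ which is homogeneous of weight $n$. Then $Q(E)$ is the image under a correspondence of an element of $F^nCH_0(Y)$, for some smooth projective variety $Y$.
\end{thm}

Elements of $F^1CH_0(Y)$ have degree zero, so the theorem includes the vanishing of $c_n(E)$ modulo algebraic equivalence.

\begin{proof}
In cases a) and b) we take $D=\emptyset$, zero Higgs fields, and steps of kind (F). In case c) we fix a lifting and use steps of kind (C). We need the following results of Langer. The numbering of \cite{La5} is that of the arXiv version.
\begin{itemize}
\item[(L1)] Semistable bundles, and semistable Higgs bundles, of given rank with numerically trivial Chern classes form bounded families (\cite[Theorem 4.2]{La1}, \cite[Theorem 1.2]{La5}).
\item[(L2)] If $\dim X\ge2$ and $a$ is large, all stable members of these families remain stable on every smooth divisor in $|aH|$ transversal to the strata of $D$ (\cite[Theorem 5.2]{La1}, \cite[Theorem 1.6]{La5}). For Higgs bundles this requires that $(X,D)$ lifts and that the rank is at most $p$.
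\item[(L3)] In case c) there are semistable graded Higgs sheaves $E_0=\gr\,E$ and $E_{m+1}=\gr\,\Ca E_m$, for suitable Griffiths transverse filtrations \cite[Theorems 1.3--1.5]{La5}.
\item[(L4)] If $(X,D)$ lifts, a semistable Higgs sheaf of rank at most $p$ with trivial $\ell$-adic Chern classes is locally free. So are its Jordan-H\"older factors, and their $\ell$-adic Chern classes are trivial too \cite[Theorems 2.1, 2.2]{La5}.
\end{itemize}

Call a {\it chain} an infinite sequence $E_0,E_1,\ldots$ of stable Higgs bundles on $X$ with numerically trivial Chern classes, such that either all $(E_m,E_{m+1})$ are steps (a forward chain), or all $(E_{m+1},E_m)$ are steps (a backward chain).

\begin{lem}\label{chains}
There are finitely many chains $(E^{(i)}_m)_{m\ge0}$, all in the same direction, and an integer $\mu$, such that
$$c_j\Big(\bigoplus_iE_0^{(i)}\Big)=p^{\mu j}\,c_j(E)\qquad\text{for all }j.$$
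\end{lem}
\begin{proof}[proof of lemma]
In case a), some shift $(E_m)_{m\ge m_0}$ is a successive extension of stratified bundles all of whose terms are stable, with numerically trivial Chern classes \cite[Lemma 2.1, Proposition 2.3]{EM}. These are backward chains, and $\mu=-m_0$.

In case b), some $(\Fr^\mu)^*E$ is a successive extension of bundles with numerically trivial Chern classes all of whose Frobenius pullbacks are stable \cite[Theorem 4.1 and \S5]{La3}. These start forward chains.

In case c) we show by induction on the rank that
$$(\Fr^\mu)^*[E]=\sum_i[E_0^{(i)}]\quad\text{in }K_0(X)$$
for some $\mu\ge0$ and some forward chains. Consider the sequence in (L3). By \eqref{kclass}, (L4) and induction on $m$, each $E_m$ is locally free with class $(\Fr^m)^*[E]$. Being graded of rank at most $p$, it is nilpotent. So the pairs $(E_m,E_{m+1})$ are steps. If all $E_m$ are stable, they form a chain. Otherwise, by (L4), the induction hypothesis applies to the Jordan-H\"older factors of some $E_m$. Dropping the first terms of the resulting chains, we can use the same exponent for all these factors.
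\end{proof}

We now construct the data of section 3. For each $i$ there is a smooth $k$-scheme $B^{(i)}$ of finite type, with a step $(\sE^{(i)},\sE'^{(i)})$ on $X\times B^{(i)}$, which has all the steps of the $i$-th chain among its fibers. For kind (F) this follows from (L1). For kind (C), (L1) gives a family of nilpotent Higgs bundles containing the $E_m^{(i)}$, and we must also parametrize the filtrations. Since $E^{(i)}_{m+1}$ is stable, its nonzero graded pieces have consecutive indices. These pieces are direct summands of members of a bounded family. Idempotent endomorphisms of such bundles are parametrized by a scheme of finite type, so only finitely many Hilbert polynomials occur. Hence the filtrations lie in finitely many relative flag schemes, in which local freeness of the graded pieces is an open condition and transversality is a closed one. In both cases we make the parameter scheme smooth by stratifying it.

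\begin{lem}\label{curve}
There is a smooth curve $C\subset X$, transversal to $D$ and liftable to $\tilde X$ in case c), such that
\begin{itemize}
\item[a)] all Higgs bundles $E^{(i)}_m|_C$ are stable;
\item[b)] if $G,G'$ are among the fibers of the $\sE^{(i)}$ and $\sE'^{(i)}$, and $G|_C\cong G'|_C$, then $G\cong G'$ as vector bundles.
\end{itemize}
\end{lem}
\begin{proof}[proof of lemma]
If $X$ is a curve, take $C=X$. Otherwise, by boundedness, Serre duality and Serre vanishing, for large $a$ we have
$$H^j\big(X,\sH om(G,G')(-aH)\big)=0\qquad(j=0,1)$$
for all such $G,G'$. So for $X'\in|aH|$, homomorphisms between $G|_{X'}$ and $G'|_{X'}$ extend uniquely to $X$. In particular an isomorphism and its inverse extend. Take $X'$ smooth and transversal to the strata of $D$, with $a$ as in (L2). In case c), take $a$ divisible by $p$ and such that $H^1(X,\sO(aH))=0$. The $p$-th power of a line bundle lifts to $\tilde X$, and then the equation of $X'$ lifts as well. Now conclude by induction on the dimension.
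\end{proof}

Replace $B^{(i)}$ by the open subset on which the restrictions of $\sE^{(i)}_b$ and $\sE'^{(i)}_b$ to $C$ are stable of degree $0$. It still contains all steps of the $i$-th chain. Let $r_i$ be the rank of that chain, and put
$$B=\prod_iB^{(i)},\qquad P=\prod_iP_{r_i},\qquad Z=Q\Big(\bigoplus_i\sE^{(i)}\Big)\in CH^n(B\times X).$$
We give $P$ the product polarization. The restrictions to $C$ of the $\sE^{(i)}$ define $s:B\to P$, and those of the $\sE'^{(i)}$ define $t:B\to P$.

By lemma \ref{curve} b), a closed point of $s(B)\cup t(B)$ determines up to isomorphism the tuple of vector bundles on $X$ from which it arises. Let $\phi$ assign to this point the value of $Q$ on the direct sum of the tuple, and put $\phi=0$ elsewhere. Then assumption i) of section 3 holds by \eqref{chern}, and assumption ii) holds by proposition \ref{height}.

The tuples $(E^{(i)}_m|_C)_i$ define points $x_m\in P(k)$ as in theorem \ref{orbit}. By lemma \ref{chains}, $\phi(x_0)=p^{\mu n}Q(E)$. So theorem \ref{orbit} finishes the proof.
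\end{proof}

\begin{cor}\label{red}
Let $X$ be the special fiber of a smooth projective scheme $\sX$ over $W(k)$, and let $K$ be a finite extension of the fraction field of $W(k)$. Let $E$ be a bundle of rank at most $p$ on $\sX_K$ with an integrable connection. Then the specialization of $c_n(E)$ lies in $F^nCH^n(X)$.
\end{cor}
\begin{proof}
In characteristic zero the connection is semistable, and its $\ell$-adic Chern classes vanish. After enlarging $K$, it has a Griffiths transverse filtration whose graded Higgs sheaf $(G,\theta)$ is semistable \cite[Theorem 5.5]{La4}. Multiplying $\theta$ by a power of $p$, we can extend $(G,\theta)$ to a Higgs sheaf which is flat over the ring of integers of $K$. By \cite[Theorem 5.1]{La4} the extension can be chosen with semistable special fiber. The Chern classes of this fiber are the specializations of those of $E$. By (L4) it is locally free, so it is of flat type c).
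\end{proof}

\section{The class of $c_n$ in a family}

Let $k_0$ be a finite or an algebraically closed field of characteristic $p$. Let $S$ be a smooth $k_0$-variety with function field $K$, and let $k$ be an algebraic closure of $K$. Let $f:\sX\to S$ be a smooth projective morphism with connected geometric generic fiber $X$. We write $L$ for the Leray filtration on $H^{2n}(\sX,\Q_\ell(n))$, with graded pieces
$$\gr^j_L=H^j\big(S,R^{2n-j}f_*\Q_\ell(n)\big).$$
It plays the role of the filtration by differentials from the base in the introduction.

\begin{cor}\label{leray}
Let $E$ be a vector bundle on $\sX$ whose restriction to $X$ is of flat type. After replacing $S$ by a dense open subset, one has
$$c_n(E)\in L^nH^{2n}(\sX,\Q_\ell(n)).$$
In particular, for $n\ge2$ the Abel-Jacobi class of $c_n(E)$ in $H^1\big(K,H^{2n-1}(X,\Q_\ell(n))\big)$ is zero.
\end{cor}
\begin{proof}
Let $Y$ be a smooth projective $k$-variety. A class $z\in CH^r(Y)$ spreads out to a smooth projective family over a smooth $k_0$-variety $S'$ with $K\subset k_0(S')\subset k$. Any two such models become isomorphic after a further base change of this type. Let $G^jCH^r(Y)$ consist of those $z$ whose cohomology class lies in $L^j$ on some model.

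A correspondence spreads out too, and gives a morphism between the total direct images on $S'$. It therefore respects $L$. On $\gr^j_L$ it acts through a map of lisse sheaves $R^{2s-j}\to R^{2r-j}$, which is zero if it is zero at the geometric generic point. So $G$ is admissible, and $F\subset G$.

By theorem \ref{main}, the class of $c_n(E)$ lies in $L^n$ after a base change $g:S'\to S$ as above. Shrinking $S$, we may assume that $g$ is finite and flat. The trace $g_*\Q_\ell\to\Q_\ell$ then shows that the class lies in $L^n$ over $S$.
\end{proof}

\begin{remark}
The index $n$ cannot be improved. Let $J$ be an ordinary elliptic curve over $k_0=\bar\F_p$, let $S=J^n$ and $\sX=J^n\times S$, and let $E$ be the sum of the $n$ Poincar\'e bundles. It is numerically flat on $X$. The class of $c_n(E)$ is a nondegenerate tensor in
$$H^1(J)^{\otimes n}\otimes H^1(J)^{\otimes n}\subset H^n(S)\otimes H^n(X).$$
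Let $U\subset S$ be dense and open, with $J$ and $U$ defined over $\F_q$. The eigenvalues of Frobenius on the kernel of $H^n(S)\to H^n(U)$ are divisible by $q$, while the $n$-th power of the unit root of $J$ is not. So the class is nonzero in $\gr^n_L$ over every $U$. By the proof of corollary \ref{leray}, $c_n(E|_X)\notin F^{n+1}CH^n(X)$.
\end{remark}

We do not know whether theorem \ref{main} holds for the bundles underlying arbitrary crystals, with no assumption on the rank or on a lifting of $X$.

\end{document}
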